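# The steady state of the asymmetric Sherrington–Kirkpatrick model at every positive temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** Crisanti and Sompolinsky predicted in 1988 that the Sherrington–Kirkpatrick model with fully asymmetric couplings has no spin-glass phase, and that its steady state is described by dynamical mean-field theory. We prove this at every positive temperature and in every uniform external field, for both Glauber and parallel dynamics. From any initial state, even one chosen after seeing the couplings, macroscopic observables relax to the mean-field steady state in a time independent of the system size, and stay there at all later times. In particular the limits $t\to\infty$ and $N\to\infty$ commute. We determine the local magnetizations, overlap, autocorrelation and entropy production of the stationary measure.

## 1. Introduction

### 1.1 The model

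Let $A=A_N$ be $N\times N$ matrices with independent $\mathcal N(0,1/N)$ entries, independent for different $N$. Let $J$ be $A$ with its diagonal set to zero. Let $f:\mathbb R\to(-1,1)$ have bounded first and second derivatives. The main example is $f(u)=\tanh(\beta u+h)$.

The state is $X_t\in\{\pm1\}^N$ and the local fields are $H_t=JX_t$. We treat two dynamics together.

* **Glauber** (continuous time). Each site has a rate-one clock. When the clock at $i$ rings, spin $i$ is resampled with mean $f(H_{t-}(i))$.
* **Parallel** (integer time). At each time $t$, the spins are resampled independently with means $f(H_{t-1}(i))$.

Write $P_x,E_x$ for the chain started at $x$, with $J$ fixed. The chain has a unique stationary law $\pi$. It is not reversible, and no formula for $\pi$ is available.

### 1.2 Previous results

Following Hertz, Grinstein and Solla [1], Crisanti and Sompolinsky [2] predicted that the fully asymmetric model is ergodic and has no spin-glass phase. Mézard and Sakellariou [3] derived equations for the local magnetizations of a given sample. Aguilera, Igarashi and Shimazaki [4] computed the steady-state entropy production. These derivations are not rigorous, and the steady-state calculations take $N\to\infty$ before $t\to\infty$.

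Rigorous mean-field limits for such systems were proved by large deviations:

* for Langevin dynamics, by Ben Arous and Guionnet [5] and Guionnet [6];
* for Glauber dynamics, by Grunwald [7];
* for discrete-time networks, by Moynot and Samuelides [8] and Faugeras and MacLaurin [9].

Later work gives universality [10, 11] and rates of convergence [12]. Disorder-dependent initial conditions are studied in [13, 14].

All these limit theorems concern a fixed time horizon. Arnese and Hu [12] note that the dependence of their constants on the horizon precludes uniform-in-time results. Such theorems do not identify $\pi$, which might be carried by traps that a generic trajectory needs a very long time to find. For symmetric couplings at low temperature, traps do exist [15]. To my knowledge, the steady state of the asymmetric model has not been determined rigorously before.

### 1.3 Results

Let $\langle u,v\rangle=N^{-1}\sum_i u(i)v(i)$, with norm $\|\cdot\|$. Scalar functions act coordinatewise, and $Z$ denotes a standard Gaussian. Let $\lambda$ be the law $\mathrm{Exp}(1)$ for Glauber dynamics and $\delta_1$ for parallel dynamics. Put $\bar\lambda(t)=\lambda((t,\infty))\le e^{-t}$. In the parallel case all times are integers, and statements about continuity in time should be ignored.

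**The mean-field flow.** Put
$$F_v(\xi)=Ef(\xi+\sqrt v Z),\qquad \Psi(m)=F_{1-\|m\|^2}(Jm).$$
The map $\Psi$ sends $[-1,1]^N$ to itself. When $\|J\|_{op}\le3$, it is Lipschitz with a constant independent of $N$. For $y\in[-1,1]^N$, let $M_ty=m_t$ solve
$$m_t=\bar\lambda(t)\,y+\int_{(0,t]}\Psi(m_{t-s})\,\lambda(ds).\tag{1}$$
This means $\dot m=-m+\Psi(m)$ or $m_{t+1}=\Psi(m_t)$, respectively. It is the large-$N$ form of the equations of [3]. By Brouwer's theorem $\Psi$ has a fixed point. Let $z=z_N$ be the lexicographically smallest one.

**The mean-field steady state.** Let $\Phi(r)=Ef(Z)f(Z')$, where $Z,Z'$ are standard Gaussians with correlation $r$. Hermite expansion gives $\Phi(r)=\sum_k b_k^2r^k$. Since $\Phi(0)\ge0$ and $\Phi(1)<1$, there is $q\in[0,1)$ with $\Phi(q)=q$. For $|r|\le1$ we have $|r^k-q^k|\le|r-q|\frac{1-q^k}{1-q}$, and hence
$$|\Phi(r)-q|\le\theta|r-q|,\qquad \theta=\frac{\Phi(1)-q}{1-q}<1.\tag{2}$$
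So $q$ is unique, and $q=0$ if $f$ is odd.

For parallel dynamics, put $C_*(0)=1$ and $C_*(t)=q$ for $t\ge1$. For Glauber dynamics, define $C_*$ by
$$C_*(0)=1,\qquad C_*'=-\Big(2\int_q^{C_*}(r-\Phi(r))\,dr\Big)^{1/2}.\tag{3}$$
On $[q,1]$ we have $(1-\theta)(r-q)\le r-\Phi(r)\le r-q$. Thus the right side of (3) is Lipschitz, and $C_*$ is convex and decreases exponentially to $q$. By Pólya's criterion there is a centered stationary Gaussian process $D^*$ with covariance $C_*(|t-s|)-q$.

A *spin driven by* a path $g$ is a single spin updated by the rule of §1.1, with $g$ as its field. An *observable* $\varphi(S,G)$ is a bounded Lipschitz function of the values of a spin path $S$ and a field path $G$ at finitely many nonnegative times. For $\xi\in\mathbb R$, put
$$\bar\varphi(\xi)=E\varphi(S,\xi+D^*),$$
where $S$ is driven by $\xi+D^*$ from time $-\infty$.

**Theorem 1.** *For either dynamics, the following hold almost surely.*

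*(a) The flow gives the magnetizations at all times and from all initial states:*
$$\lim_{N\to\infty}\ \sup_x\ \sup_{t\ge0}\|E_xX_t-M_tx\|=0.$$

*(b) We have $\|z\|^2\to q$, and the empirical law of the coordinates of $Jz$ tends to $\mathcal N(0,q)$. Moreover*
$$\omega(t):=\limsup_{N\to\infty}\sup_{y\in[-1,1]^N}\|M_ty-z\|\longrightarrow0\qquad(t\to\infty).$$

*(c) For every observable $\varphi$ and every $\varepsilon>0$, there are deterministic $T<\infty$ and $c>0$ with the following property. For all large $N$, all $x\in\{\pm1\}^N$, all $\psi\in[-1,1]^N$ and all $t\ge T$,*
$$P_x\left(\Big|\frac1N\sum_i\psi(i)\Big[\varphi\big(X_{t+\cdot}(i),H_{t+\cdot}(i)\big)-\bar\varphi\big((Jz)(i)\big)\Big]\Big|>\varepsilon\right)\le e^{-cN}.$$

Here $x$, $\psi$ and $t$ may depend on $J$ and $N$. In particular, (c) holds for the stationary chain.

**Corollary 2.** *Almost surely:*

1. *$\|E_\pi X-z\|\to0$. For every $\varepsilon>0$, two independent samples from $\pi$ satisfy $|\langle X,X'\rangle-q|\le\varepsilon$ except with exponentially small probability. In zero field the overlap therefore vanishes at every positive temperature.*
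2. *There is no aging:*
$$\lim_{T\to\infty}\limsup_{N\to\infty}\ \sup_x\sup_{s\ge T,\ t\ge0}\big|E_x\langle X_s,X_{s+t}\rangle-C_*(t)\big|=0.$$
3. *For $f(u)=\tanh(\beta u+h)$, the steady-state entropy production per site converges to*
$$\beta^2\Big(1-\int C_*\,d\lambda\Big)\,E\operatorname{sech}^2(\beta Z+h).$$

For parallel dynamics $\int C_*\,d\lambda=q$, so item 3 proves formula (54) of [4] for centered couplings and a uniform field. The theorem concerns macroscopic observables and does not bound the total-variation mixing time.

### 1.4 Method

The starting point is the key idea of Faugeras and MacLaurin [9], which goes back to [5, 8]. For a fixed trajectory, the fields are Gaussian, with a covariance determined by the empirical measure. Averaging over the couplings therefore gives a rate function which is a relative entropy with respect to a system driven by Gaussian fields with that covariance.

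In those works the limit is a zero of the rate function. An initial state that depends on $J$ forces us to consider all measures of rate at most $\log2$. However, this bound grows neither with the time horizon nor with the number of replicas started from that state. It thus gives absolute continuity with respect to a Gaussian system on an infinite horizon (§3).

From this we deduce that orbits of (1) nearly return to points they have already visited (§§4–5). The later fields of a returning orbit reveal its starting point. This mutual information cancels the cost of the initial state and forces the fields to be Gaussian (§6). Using an entropy inequality to force Gaussianity of a limit object is in the spirit of Backhausz and Szegedy [16].

## 2. The single-spin problem

The time since a spin last read its field has law $\lambda$. So a spin driven by $g$ from time $0$ satisfies
$$ES_t=\bar\lambda(t)S_0+\int_{(0,t]}f(g_{t-u})\,\lambda(du).\tag{4}$$
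Spins driven by $g$ and $g'$ can be coupled, using the same update times and uniform variables, so that
$$P(S_t\ne S'_t)\le\bar\lambda(t)1_{S_0\neq S_0'}+\|f'\|_\infty\int_{(0,t]}|g_{t-u}-g'_{t-u}|\,\lambda(du).\tag{5}$$

Suppose $S$ is driven from $-\infty$ by a centered Gaussian process with unit variance and covariance $C$. For $s\le t$, distinguishing whether an update occurs in $(s,t]$ gives
$$ES_sS_t=(\mathcal TC)(s,t):=\bar\lambda(t-s)+\int_{(0,t-s]}\!\int\Phi\big(C(s-w,t-u)\big)\,\lambda(dw)\,\lambda(du).\tag{6}$$

**Lemma 3.** *The kernel $C_*(|t-s|)$ is the unique symmetric Borel kernel on two-sided time, with values in $[-1,1]$, such that $\mathcal TC=C$.*

*Proof.* Let $C$ be a solution and put $\ell=\inf C$. If $\ell<q$, then (2) and the monotonicity of $\Phi$ on $[0,1]$ give $\Phi(C)\ge q-\theta(q-\ell)$. Since (6) is a convex combination, we get $\ell\ge q-\theta(q-\ell)>\ell$, which is absurd. Hence $C\ge q$.

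The operator $\mathcal T$ is monotone on kernels with values in $[q,1]$. So $\mathcal T^nq$ and $\mathcal T^n1$ converge monotonically to solutions that depend only on $|t-s|$, and every solution lies between these two. It remains to identify such a solution $C(t)$.

In the parallel case, $C(t)=\Phi(C(t))$ for $t\ge1$, so $C(t)=q$. In the Glauber case,
$$C(t)=e^{-t}+\int_0^te^{-(t-u)}\int_0^\infty e^{-w}\Phi(C(u+w))\,dw\,du .$$
Differentiating twice gives $C''=C-\Phi(C)\ge0$. Being bounded and convex, $C$ is nonincreasing and $C'\to0$. Its limit must be $q$, since otherwise $C''$ would be bounded away from $0$. Multiplying by $C'$ and integrating gives (3). ∎

## 3. An entropy inequality

Almost surely, $\|J\|_{op}\le3$ for large $N$ and $\|J-A\|_{op}\to0$. With the disorder fixed, call a sequence of events *negligible* if their probabilities decay exponentially in $N$.

### 3.1 Discretization and Gaussian averaging

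For $\delta=2^{-j}$, let the *grid* be the multiples of $\delta$ in the Glauber case and the integers in the parallel case. The *$\delta$-chain*, with law $P^\delta_x$, resamples spin $i$ with mean $(1-\sqrt\delta)f((AX_{t'})(i))$. Here $t'$ is the last grid time strictly before the update.

**Lemma 4.** *For each integer $T$ there is $K$ such that, for every $\delta$, the likelihood ratio $L_T=dP_x/dP_x^\delta$ on $[0,T]$ is at most $e^{K\sqrt\delta N}$ outside a $P_x$-negligible event, uniformly in $x$.*

*Proof.* In the Glauber case, let $r_i$ and $r_i^\delta\ge\sqrt\delta/2$ be the flip rates of the two chains. Put
$$V_t=\int_0^t\sum_i\frac{(r_i-r_i^\delta)^2}{r_i^\delta}\,ds .$$
The process $L$ is multiplied by $r_i/r_i^\delta$ when spin $i$ flips, and has logarithmic drift $-\sum_i(r_i-r_i^\delta)$ between flips. Hence $L_te^{-V_t}$ is a $P_x$-martingale.

Outside a negligible event, each grid interval in $[0,T]$ contains at most $2\delta N$ rings. Then $\|X_t-X_{t'}\|^2\le8\delta$, so $\sum_i(r_i-r_i^\delta)^2=O(\delta N)$ for large $N$. Thus $V_T=O(T\sqrt\delta N)$, and Markov's inequality for $L_Te^{-V_T}$ finishes the proof.

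In the parallel case, let $V_t$ be the sum, over steps and sites, of the $\chi^2$-divergences between the two update laws. Then $L_te^{-V_t}$ is a supermartingale, and $V_T$ obeys the same bound. ∎

Now let $Y^1,\dots,Y^k$ be independent and uniform on $\{\pm1\}^N$. Run $n$ independent $\delta$-chains from each $Y^a$ up to time $T$. Let $\sigma_i$ be the vector of all spins at site $i$, over all chains and grid times. Put
$$g_i=\sum_jA_{ij}\sigma_j,\qquad\Gamma=\frac1N\sum_j\sigma_j\sigma_j^{\mathsf T}.$$
Given $A$, the probability of the array $(\sigma_i)$ is $\prod_ip(\sigma_i\mid g_i)$. Here $p(\cdot\mid g)$ is the law of a single-site array in prescribed fields $g$.

Let $Q^{\Gamma,\delta}$ be the probability measure $p(\sigma\mid g)\,\mathcal N(0,\Gamma)(dg)$. For bounded continuous $\phi$, define the function of $A$
$$\Xi_N=E^\delta\exp\Big(\sum_i\phi(\sigma_i,g_i)-N\log Q^{\Gamma,\delta}(e^\phi)\Big).$$

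For a fixed array, the $g_i$ are independent $\mathcal N(0,\Gamma)$ vectors under the law of $A$. So the arrays with a given $\Gamma$ contribute at most
$$Q^{\Gamma,\delta}(e^\phi)^{-N}\prod_i\sum_{\sigma_i}\int e^{\phi(\sigma_i,g)}p(\sigma_i\mid g)\,\mathcal N(0,\Gamma)(dg)=1$$
to the mean of $\Xi_N$. Since $\Gamma$ takes polynomially many values, Markov's inequality and Borel–Cantelli give, almost surely,
$$\Xi_N\le e^{o(N)}.\tag{7}$$

We require (7) for all $k,n,T,\delta$ and, for each finite set of coordinates, for all $\phi$ in a countable dense set of compactly supported continuous functions of those coordinates. **From now on, fix a disorder sequence with all these almost sure properties.**

### 3.2 Limit systems

Take countably many sequences of vectors $u_N\in[-1,1]^N$, which may depend on $J$ arbitrarily. Along a subsequence of $N$, the joint law of all the pairs $(u_N(i),(Ju_N)(i))$ at a uniform site $i$ converges. We call the limit a *limit system*. It consists of random variables $(u,Ju)$ on a probability space $\Omega$, with expectation $\mathbf E$.

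We keep the notation $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for $L^2(\Omega)$, and write $\rightharpoonup$ for weak convergence there. We use three facts.

* Inner products of the vectors $u_N$ converge. By Fatou's lemma, $J$ extends to a linear map of norm at most $3$ from the closed span $\mathcal H$ of the variables $u$ into $L^2(\Omega)$. So $\Psi$ is defined and Lipschitz on $\{u\in\mathcal H:|u|\le1\}$. By Gronwall's inequality, a solution of (1) in this set is determined by its initial value.
* By passing to a further subsequence, we can adjoin countably many more sequences without changing the law of those already present.
* For a family indexed by time, we include the dyadic times and any finitely many other times of interest, and extend by $L^2$-continuity. With every $y_N$ we include its orbit $M_ty_N$. The limit $M_ty$ solves (1), as one sees from Riemann sums.

We always include $z$.

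### 3.3 The inequality

Let $y^1,y^2,\dots$ belong to a limit system. Define a law $\mathbb P_N$ as follows. The vectors $Y^a\in\{\pm1\}^N$ are independent, have independent coordinates, and have means $y_N^a$. Given these, the $X^{ab}$, $b\ge1$, are independent trajectories of the true chain started at $Y^a$.

Suppose that one realization of these vectors for each $N$ has been adjoined to the system. For $k\le\infty$, let $\mu_k$ be the limiting law of all spins and fields
$$(X_t^{ab},JX_t^{ab}),\qquad a\le k,\quad b\ge1,\quad t\ge0.$$
Let $Q_k$ be the following law on the same coordinates.

* The initial spins $(Y^a)_{a\le k}$ have the same law as under $\mu_k$.
* The fields are independent of the initial spins. They are centered Gaussian, with covariances $\langle X_s^{ab},X_t^{a'b'}\rangle$.
* Given the fields and initial spins, the spin paths are independent, each driven by its own field.

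Write $\mathrm{Ent}$ for Shannon entropy, $I$ for mutual information, and $\mathrm{ent}(y)$ for the entropy of a $\pm1$ variable with mean $y$.

**Proposition 5.** *For almost every sequence of realizations, every resulting limit system satisfies:*

1. *$\|X_s^{ab}-X_t^{ab}\|^2\le8|s-t|$.*
2. *Given $(y^a)_a$, the $Y^a$ are independent with means $y^a$.*
3. *For every finite $k$,*
$$\mathrm{KL}(\mu_k\,|\,Q_k)\le\mathrm{Ent}(Y^1,\dots,Y^k)-\sum_{a\le k}\mathbf E\,\mathrm{ent}(y^a).\tag{8}$$

*This remains true if $\mathbb P_N$ is replaced by a law whose restriction to each fixed finite set of trajectories has density at most $e^{o(N)}$ with respect to $\mathbb P_N$.*

*Proof.* We discard countably many negligible events, each involving finitely many trajectories. They remain negligible under the permitted change of law. By Borel–Cantelli, each occurs for only finitely many $N$.

Item 1 follows by counting rings, and is trivial in the parallel case. Item 2 follows from Hoeffding's inequality, applied to countably many test functions.

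For item 3, fix $k,n,T,\delta,\phi$ as in (7), and consider the trajectories with $a\le k$ and $b\le n$. The log-density of $(Y^a)_{a\le k}$ with respect to the uniform law is $\sum_{a,i}\log(1+Y^a(i)y_N^a(i))$. Its mean is $NR_N$, where
$$R_N\to R:=k\log2-\sum_{a\le k}\mathbf E\,\mathrm{ent}(y^a).$$
The summands are independent, are bounded above, and have uniformly bounded second moments. By Bernstein's inequality, the sum is at most $N(R+\sqrt\delta)$ outside a negligible event.

Together with Lemma 4, this shows that outside a negligible event the density of our trajectories with respect to the uniformly started $\delta$-chains is at most $e^{N(R+K'\sqrt\delta)}$. Here $K'$ does not depend on $\delta$. By (7) and Markov's inequality, outside a negligible event,
$$\frac1N\sum_i\phi(\sigma_i,g_i)-\log Q^{\Gamma,\delta}(e^\phi)\le R+(K'+1)\sqrt\delta .$$

Let $N\to\infty$, using $\|A-J\|_{op}\to0$ and continuity in $\Gamma$. Then let $\delta\to0$, using item 1 and the coupling behind (5). We obtain
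$$\mu_k(\phi)-\log Q_k^{\rm unif}(e^\phi)\le R,$$
where $Q_k^{\rm unif}$ is $Q_k$ with uniform initial spins.

The bound does not depend on $n$ or $T$. The Donsker–Varadhan formula therefore gives $\mathrm{KL}(\mu_k|Q_k^{\rm unif})\le R$. Finally, the chain rule gives
$$\mathrm{KL}(\mu_k|Q_k^{\rm unif})=k\log2-\mathrm{Ent}(Y^1,\dots,Y^k)+\mathrm{KL}(\mu_k|Q_k).\qquad∎$$

## 4. Weak limits

In this section, fix $k\le\infty$ with $\mu_k\ll Q_k$. By (8), every finite $k$ qualifies. Let $\mathcal H_k$ be the closed span of the $X_t^{ab}$ with $a\le k$. By Kolmogorov's criterion, the fields have continuous versions under $Q_k$, and hence under $\mu_k$.

**Lemma 6.** *(a) Suppose $u_j\in\mathcal H_k$, $u_j\rightharpoonup u$ and $\|u_j-u\|^2\to d$. Then, for every bounded continuous $g$,*
$$g(Ju_j)\rightharpoonup E_Z\,g(Ju+\sqrt dZ).$$

*(b) Fix $a\le k$ and put $m_t=M_tY^a$. Then $X_t^{ab}\rightharpoonup m_t$ as $b\to\infty$. In particular $m_t\in\mathcal H_k$.*

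*(c) Suppose also that $\langle X_s^{ab},X_t^{ab}\rangle\to C(s,t)$ along a subsequence of $b$. Along that subsequence, for every observable $\varphi$,*
$$\varphi(X^{ab},JX^{ab})\rightharpoonup E'\varphi(S,Jm+D).$$
*Here $D$ is a centered Gaussian process independent of $\Omega$, with covariance $C(s,t)-\langle m_s,m_t\rangle$. The spin $S$ starts at $Y^a$ and is driven by $Jm+D$. The expectation $E'$ is over $D$ and the updates.*

*Proof.* Under $Q_k$, the fields extend linearly to an isonormal Gaussian process $(W(u))_{u\in\mathcal H_k}$. Approximating $u$ by finite linear combinations and using $\mu_k\ll Q_k$ shows that $W(u)=Ju$ almost surely under $\mu_k$.

Testing a bounded function of the spins and fields against an element of $L^2(\Omega)$ amounts to integrating it under $Q_k$ against some $\Lambda\in L^1(Q_k)$. If the function depends only on $(Y,W)$, we may replace $\Lambda$ by its conditional expectation given $(Y,W)$. For uniformly bounded functions, we may then assume by $L^1$-approximation that $\Lambda$ is a bounded continuous function of finitely many $Y^{a'}$ and $W(v)$.

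For (a), write $W(u_j)=W(u)+W(u_j-u)$. The last term has variance tending to $d$, and its covariance with each fixed $W(v)$ tends to $0$. It is therefore asymptotically independent of $(\Lambda,W(u))$. This proves (a).

For (b) and (c), Proposition 5(1) lets us extract from any subsequence a further one along which $X^{ab}_t\rightharpoonup n_t$ and $\langle X_s^{ab},X_t^{ab}\rangle\to C(s,t)$ for all $s,t$.

Let $\hat\varphi(x,g)$ be the mean of $\varphi(S,g)$ for a spin started at $x$ and driven by $g$. By (5), it is continuous in $g$. Under $Q_k$, the differences $\varphi-\hat\varphi$ for different replicas $b$ are orthogonal and uniformly bounded. Their integrals against any $\Lambda\in L^1(Q_k)$ thus tend to $0$, so we may replace $\varphi$ by $\hat\varphi$.

The Gaussian processes $W(X^{ab}_t-n_t)$ are tight in the space of continuous paths. As in (a), they converge in law to an independent Gaussian process with covariance $C(s,t)-\langle n_s,n_t\rangle$. This proves (c) with $n$ in place of $m$.

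Now take $\varphi=S_t$. Since $\operatorname{Var}D_t=1-\|n_t\|^2$, formula (4) shows that $n$ solves (1) with initial value $Y^a$. By uniqueness $n=m$, whichever subsequence was chosen. ∎

The next lemma says that the flow turns weak convergence into almost strong convergence.

**Lemma 7.** *There is a positive function $\rho(t)\to0$, depending only on $f$, with the following property. Let $m^j$ be solutions of (1) with values in $\{u\in\mathcal H_k:|u|\le1\}$. Then, along a subsequence, there is a solution $u$ such that for all $t$,*
$$m^j_t\rightharpoonup u_t,\qquad\lim_j\|m_t^j-u_t\|^2\le\rho(t).$$

*Proof.* Since $|f|<1$, Chebyshev's inequality gives $\kappa\in(0,1)$ such that $Ef(\xi)^2\le1-\kappa$ for every random variable with $E\xi^2\le9$.

First consider $u_j\rightharpoonup u$ in $\mathcal H_k$, with $|u_j|\le1$ and $\|u_j-u\|^2\to d$. Put $v=1-\|u\|^2$, so that $1-\|u_j\|^2\to v-d\ge0$. Lemma 6(a), applied to $F_{v-d}$ and to its square, gives $\Psi(u_j)\rightharpoonup\Psi(u)$ and
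$$\lim_j\|\Psi(u_j)-\Psi(u)\|^2=\mathbf E\operatorname{Var}_ZF_{v-d}(Ju+\sqrt dZ).$$

Fix $\xi$, and let $c_l$ be the Hermite coefficients of $f(\xi+\sqrt vZ)$. With the convention $0/0=0$,
$$\operatorname{Var}F_{v-d}(\xi+\sqrt dZ)=\sum_{l\ge1}c_l^2(d/v)^l\le\frac dv\operatorname{Var}f(\xi+\sqrt vZ).$$
The second moment of $Ju+\sqrt vZ$ is at most $9\|u\|^2+v\le9$. Therefore
$$\lim_j\|\Psi(u_j)-\Psi(u)\|^2\le\frac dv\big(1-\kappa-\|\Psi(u)\|^2\big)\le(1-\kappa)\frac dv\big(1-\|\Psi(u)\|^2\big).\tag{9}$$

Solutions of (1) are uniformly Lipschitz in time. So along a subsequence, $m_t^j\rightharpoonup u_t$ and $\|m_t^j-u_t\|^2\to d(t)$ for all $t$. By the weak continuity of $\Psi$ just proved, $u$ solves (1). Put
$$v(t)=1-\|u_t\|^2,\qquad r(t)=d(t)/v(t)\le1,\qquad w(t)=1-\|\Psi(u_t)\|^2\in[\kappa,1].$$
Jensen's inequality in (1), together with (9), gives
$$d(t)\le\bar\lambda(t)+(1-\kappa)\int_{(0,t]}r(t-s)w(t-s)\,\lambda(ds),\qquad v(t)\ge\int_{(0,t]}w(t-s)\,\lambda(ds).$$
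In particular, $v(t)\ge\kappa/2$ for $t\ge1$.

Let $\ell\ge1$ be an integer. If $r\le r_0$ on $[L,\infty)$, splitting the integral at $s=\ell$ gives
$$r\le(1-\kappa)r_0+2e^{-\ell}/\kappa\quad\text{on }[L+\ell,\infty).$$
Iterating $\ell$ times proves the lemma with $\rho(t)=(1-\kappa)^\ell+2e^{-\ell}/\kappa^2$, where $\ell=\lfloor\sqrt t\rfloor$. ∎

## 5. Every orbit has a limit point

A *limit point* of an orbit means a strong $L^2$ limit of $M_{t_j}y$ along integer times $t_j\to\infty$.

**Lemma 8.** *(a) The realizations in Proposition 5 can be chosen so that, in addition,*
$$\|M_tY^a-M_ty^a\|^2\le3\rho(t)\quad\text{for all }a,t.\tag{10}$$

*(b) In every limit system, every orbit has a limit point.*

*Proof.* (a) Let $Y$ have independent $\pm1$ coordinates and mean $y_N$. We claim that, for fixed $t$,
$$P\big(\|M_tY-M_ty_N\|^2>3\rho(t)\big)\to0.\tag{11}$$

Suppose first that the coordinates of $y_N$ lie in a fixed finite set. We prove (11) with $2\rho(t)$ in place of $3\rho(t)$. If this fails, the event has probability bounded below along a subsequence. Apply Proposition 5 with all $y^a=y$, conditioning every $Y^a$ on that event.

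By Proposition 5(2), the right side of (8) equals $I(y;Y^1,\dots,Y^k)$. This is at most $\mathrm{Ent}(y)<\infty$ for every $k$, so $\mu_\infty\ll Q_\infty$. Also, the variables $Y^a-y$ are orthogonal, so $Y^a\rightharpoonup y$.

The orbits of the $Y^a$ lie in $\mathcal H_\infty$ by Lemma 6(b). Lemma 7 and uniqueness for (1) now give $\lim_a\|M_tY^a-M_ty\|^2\le\rho(t)$ along a subsequence. This contradicts the conditioning.

For general $y_N$, round its coordinates to a finite set with error at most $\eta$. The two corresponding sign vectors can be coupled so that $E\|Y-Y'\|^2\le2\eta$. Since $M_t$ is Lipschitz uniformly in $N$, letting $\eta\to0$ proves (11).

Finally, enumerate the dyadic times. Condition each $Y^a$ on the finite-$N$ version of (10) at the first $j_{a,N}$ of them. By (11), we can let $j_{a,N}\to\infty$ so slowly that this event has probability tending to $1$. Proposition 5 still applies, and (10) follows by right-continuity in $t$.

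(b) Take $y^1=y$ and $k=1$, with (10) in force. Then $n_t=M_tY^1$ lies in $\mathcal H_1$. Choose integers $t_j\to\infty$ with $n_{t_j}\rightharpoonup\zeta$.

For any integer $L$, Lemma 7 applied to the solutions $t\mapsto n_{t_j-L+t}$ gives
$$\liminf_j\|n_{t_j}-\zeta\|^2\le\rho(L).$$
Let $L\to\infty$. Then a subsequence of $n_{t_j}$ converges strongly to $\zeta$. By (10), so does the same subsequence of $M_{t_j}y$. ∎

## 6. Returning orbits have Gaussian fields

**Lemma 9.** *For every $\varepsilon>0$ there are $\eta>0$ and an integer $L$ such that the following holds in every limit system. Suppose that for $a=1,2$ the orbit of $y^a$ has a limit point $\zeta^a$ with $\|y^a-\zeta^a\|\le\eta$. Then*
$$|\langle M_sy^a,M_ty^{a'}\rangle-q|\le\varepsilon\qquad\text{for all }s,t\ge L\text{ and }a,a'\in\{1,2\}.$$
*Moreover, in every limit system, $\|z\|^2=q$ and $Jz\sim\mathcal N(0,q)$.*

*Proof.* Adjoin realizations as in Lemma 8(a), and take $k=2$. Let $\mathsf H$ be the collection of all fields $JX_t^{ab}$ with $a\le2$, and let $\gamma$ be its Gaussian law under $Q_2$.

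Under $Q_2$, the fields are independent of $Y=(Y^1,Y^2)$. Projecting onto $(Y,\mathsf H)$ therefore gives
$$\mathrm{KL}(\mu_2|Q_2)\ge I(Y;\mathsf H)+\mathrm{KL}(\mathrm{Law}(\mathsf H)\,|\,\gamma).$$
With (8), this yields
$$\mathrm{KL}(\mathrm{Law}(\mathsf H)\,|\,\gamma)\le\sum_{a=1,2}\big[\mathrm{Ent}(Y^a\mid\mathsf H)-\mathbf E\,\mathrm{ent}(y^a)\big].\tag{12}$$

*The right side of (12) is small.* Put $n_t^a=M_tY^a\in\mathcal H_2$. Each $Jn_t^a$ is a function of $\mathsf H$. By (1), so is $n_t^a-\bar\lambda(t)Y^a$. By (10), $\zeta^a$ is a limit point of $n^a$. Hence $\zeta^a$ is a function of $\mathsf H$.

Take $\alpha=\sqrt\eta\le1/2$, and predict $Y^a$ by the law with mean $(1-\alpha)\zeta^a$. Bounding conditional entropy by cross-entropy gives
$$\begin{aligned}\mathrm{Ent}(Y^a\mid\mathsf H)&\le-\mathbf E\log\frac{1+(1-\alpha)Y^a\zeta^a}2\\&\le-\mathbf E\log\frac{1+(1-\alpha)Y^ay^a}2+\frac\eta\alpha\\&\le\mathbf E\,\mathrm{ent}(y^a)-\log(1-\alpha)+\frac\eta\alpha .\end{aligned}$$
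The last step uses $\mathbf E[Y^a\mid y^a]=y^a$ and $1+(1-\alpha)u\ge(1-\alpha)(1+u)$.

So the right side of (12) is at most $6\sqrt\eta$. By Pinsker's inequality, the law of $\mathsf H$ is within $\Delta=\sqrt3\,\eta^{1/4}$ of $\gamma$ in total variation.

*The overlaps converge.* Let $u,u'\in\mathcal H_2$ be bounded by $1$. Under $\gamma$, add independent Gaussians of variances $1-\|u\|^2$ and $1-\|u'\|^2$ to $W(u)$ and $W(u')$. The result is a standard Gaussian pair with correlation $\langle u,u'\rangle$. Hence
$$|\langle\Psi(u),\Psi(u')\rangle-\Phi(\langle u,u'\rangle)|\le2\Delta.\tag{13}$$

Let $e(L)\le2$ be the supremum of $|\langle n_s^a,n_t^{a'}\rangle-q|$ over $s,t\ge L$ and $a,a'\in\{1,2\}$. Expand both factors by (1), and split both integrals at an integer $\ell$. Using (13) and (2), we get
$$e(L+\ell)\le\theta e(L)+2\Delta+4e^{-\ell}.$$
Iterating gives
$$e(\ell^2)\le2\theta^\ell+\frac{2\Delta+4e^{-\ell}}{1-\theta}.$$
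Choose $\eta$ small and $\ell$ large, and use (10) to replace $n_t^a$ by $M_ty^a$. This proves the first assertion.

Now take $y^1=y^2=z$. This orbit is constant, so every $\eta>0$ is allowed. It follows that $\|z\|^2=q$ and that $\mathsf H$ has law exactly $\gamma$. By (10), $z=\lim_tn_t^1$ belongs to $\mathcal H_2$. Hence $Jz\sim\mathcal N(0,q)$. ∎

## 7. Proofs of the main results

### Theorem 1(b)

The assertions about $\|z\|^2$ and $Jz$ hold in every limit system by Lemma 9, hence along the full sequence.

Fix $\varepsilon$, and take $\eta,L$ from Lemma 9. Applying the lemma to the pair $(y,z)$ shows, in every limit system:

> $(*)$ If $y$ is within $\eta$ of a limit point of its own orbit, then $\|M_ty-z\|^2\le4\varepsilon$ for all $t\ge L$.

By Lemma 8(b), every orbit contains a point $M_sy$ to which $(*)$ applies. Since $\varepsilon$ is arbitrary, every orbit in every limit system converges to $z$.

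To make this uniform, we claim that there is an integer $T_0$ such that, for all large $N$ and all $y\in[-1,1]^N$, some integer $t\le T_0$ satisfies $\|M_ty-z\|\le\eta$. Otherwise there are $N_j\to\infty$ and vectors $y_{N_j}$ whose orbits stay at distance more than $\eta$ from $z$ at all integer times up to $j$. Their limit is an orbit that does not converge to $z$, which is impossible.

So, in every limit system, every orbit comes within $\eta$ of its limit $z$ by time $T_0$. By $(*)$, $\omega(T_0+L)^2\le4\varepsilon$. The function $\omega$ is nonincreasing because the flow preserves the cube. Hence $\omega(t)\to0$. ∎

### Theorem 1(a)

Fix $t$, and suppose that $\|E_{x_N}X_t-M_tx_N\|\ge\varepsilon$ along a subsequence. Put $\psi_N=(E_{x_N}X_t-M_tx_N)/2$. Then the event $\langle\psi_N,X_t-M_tx_N\rangle\ge\varepsilon^2/4$ has probability bounded below.

Apply Proposition 5 with $y^1_N=x_N$, so that $Y^1=x$, and condition every $X^{1b}$ on this event. In the limit, $\langle\psi,X_t^{1b}-M_tx\rangle\ge\varepsilon^2/4$ for all $b$. This contradicts Lemma 6(b).

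Both $E_xX_t$ and $M_tx$ are $2$-Lipschitz in $t$, so the convergence is uniform on each interval $[0,T]$. For $t\ge T$, the Markov property at time $t-T$ shows that $E_xX_t$ is within $\omega(T)+o(1)$ of $z$. The same holds for $M_tx$. Let $T\to\infty$. ∎

### Theorem 1(c)

Suppose that no $T,c$ work for our disorder sequence. By the Markov property, a bound at time $T$ for all $x$ implies the same bound at all later times. So for each integer $T$, there are a subsequence of $N$ and vectors $x_N,\psi_N$ for which the event in (c), at time $T$, has probability $e^{-o(N)}$.

Apply Proposition 5 with $y^1_N=x_N$, conditioning every $X^{1b}$ on that event. Extract a subsequence of $b$ along which $\langle X^{1b}_s,X^{1b}_t\rangle$ converges to a kernel $C_T(s,t)$. Lemma 6(c) gives a field $G_t=JM_tx+D_t^T$ and a spin $S$ driven by it, such that
$$\mathbf E\big|E'\varphi(S_{T+\cdot},G_{T+\cdot})-\bar\varphi(Jz)\big|\ge\varepsilon.\tag{14}$$
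Here we used that $\bar\varphi$ is continuous, by (5). The same lemma, applied to the observable $S_sS_t$, gives
$$\mathbf EE'S_sS_t=C_T(s,t)=\langle M_sx,M_tx\rangle+\operatorname{Cov}(D_s^T,D_t^T).\tag{15}$$

Now let $T\to\infty$. The limit system depends on $T$, but in each system $Jz\sim\mathcal N(0,q)$ and $\|JM_tx-Jz\|\le3\omega(t)$. By (5), replacing $G$ by $Jz+D^T$ changes the spin and the field at time $T+t$ by $o(1)$ in $L^1$, for each fixed $t$. The influence of the initial spin also vanishes.

The increments of $D^T$ have variance at most $8|s-t|$. So along a subsequence, $D^T_{T+\cdot}$ converges in law, locally uniformly, to a centered Gaussian process $D^\infty$ on two-sided time. By (15),
$$C_T(T+s,T+t)\to C(s,t):=q+\operatorname{Cov}(D_s^\infty,D_t^\infty).$$

By (5), given $Jz=\xi$, the shifted spin and field converge in finite-dimensional law to $(S^\infty,\xi+D^\infty)$, where $S^\infty$ is driven from $-\infty$. Average over $\xi\sim\mathcal N(0,q)$. The limiting field is then centered Gaussian with unit variance and covariance $C$. By (15), its spin satisfies $ES_s^\infty S_t^\infty=C(s,t)$.

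Thus (6) gives $\mathcal TC=C$. By Lemma 3, $D^\infty$ has the law of $D^*$. By dominated convergence in $\xi$, the left side of (14) tends to $0$, a contradiction.

Hence suitable rational $T,c$ exist almost surely. For fixed $T,c$, validity of the bound for all large $N$ is a tail event of the independent sequence $(A_N)$. By the zero–one law, some deterministic pair works almost surely. ∎

### Corollary 2

**Item 1.** Parts (a) and (b), together with stationarity, give $\|E_\pi X-z\|\to0$. For $\varphi=S_0$ we have $\bar\varphi(Jz)=F_{1-q}(Jz)=z+o(1)$. Apply (c) to $X$ with $\psi=X'$, and then to $X'$ with $\psi=z$. Outside an exponentially small event, $\langle X,X'\rangle$ is close to $\langle z,X'\rangle$, which is close to $\|z\|^2\to q$.

**Item 2.** For fixed $t$, apply (c) with $\psi=1$ and $\varphi=S_0S_t$. By (6) and Lemma 3, the $\mathcal N(0,q)$-average of $\bar\varphi$ is $C_*(t)$. Lipschitz continuity in $t$ gives uniformity on bounded intervals.

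For large $t$, condition on $X_s$ and use (a) and (b). Then $E_x\langle X_s,X_{s+t}\rangle$ is close to $\langle E_xX_s,z\rangle$, hence close to $q=C_*(\infty)$.

**Item 3.** The steady-state entropy production is
$$\sum_{x\ne x'}\pi(x)p(x,x')\log\frac{p(x,x')}{p(x',x)},$$
where $p$ denotes the jump rate or the transition probability. Divided by $N$, it equals
$$E_\pi\langle f(H_0)-X_0,\ \beta H_0+h\rangle\quad\text{(Glauber)},\qquad\beta E_\pi\big[\langle X_1,H_0\rangle-\langle X_0,H_1\rangle\big]\quad\text{(parallel)}.$$
In the parallel case, the remaining terms cancel by stationarity.

These functions grow at most linearly in the fields, and $\|H_t\|\le3$. So (c) applies after truncation. The limiting field $G$ is centered Gaussian with covariance $C_*(|t-s|)$, and Gaussian integration by parts gives
$$Ef(G_s)G_t=C_*(|t-s|)\,Ef'(Z).$$
Also $E[S_t\mid G]=\int f(G_{t-u})\,\lambda(du)$. In the parallel case $C_*(2)=C_*(1)$. So in both cases the limit is $\beta\,Ef'(Z)\,(1-\int C_*\,d\lambda)$. Finally, $Ef'(Z)=\beta E\operatorname{sech}^2(\beta Z+h)$. ∎

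## References

1. J. Hertz, G. Grinstein, S. Solla, Irreversible spin glasses and neural networks, in *Heidelberg Colloquium on Glassy Dynamics* (1986), Springer.
2. A. Crisanti, H. Sompolinsky, Dynamics of spin systems with randomly asymmetric bonds: Ising spins and Glauber dynamics, *Phys. Rev. A* 37 (1988).
3. M. Mézard, J. Sakellariou, Exact mean field inference in asymmetric kinetic Ising systems, arXiv:1103.3433.
4. M. Aguilera, M. Igarashi, H. Shimazaki, Nonequilibrium thermodynamics of the asymmetric Sherrington–Kirkpatrick model, arXiv:2205.09886.
5. G. Ben Arous, A. Guionnet, Large deviations for Langevin spin glass dynamics, *Probab. Theory Related Fields* 102 (1995).
6. A. Guionnet, Averaged and quenched propagation of chaos for spin glass dynamics, *Probab. Theory Related Fields* 109 (1997).
7. M. Grunwald, Sanov results for Glauber spin-glass dynamics, *Probab. Theory Related Fields* 106 (1996).
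8. O. Moynot, M. Samuelides, Large deviations and mean-field theory for asymmetric random recurrent neural networks, *Probab. Theory Related Fields* 123 (2002).
9. O. Faugeras, J. MacLaurin, A large deviation principle for networks of rate neurons with correlated synaptic weights, arXiv preprint, February 2013.
10. A. Dembo, E. Lubetzky, O. Zeitouni, Universality for Langevin-like spin glass dynamics, arXiv:1911.08001.
11. J. Touboul, Universality in randomly connected neural networks: old and new on a conjecture of Geman and Hwang, arXiv:2610.38893.
12. M. Arnese, K. Hu, Quantitative propagation of chaos and universality for asymmetric Langevin spin glass dynamics, arXiv:2604.05234.
13. A. Dembo, E. Subag, Dynamics for spherical spin glasses: disorder dependent initial conditions, arXiv:1908.01126.
14. J. MacLaurin, An emergent autonomous flow for mean-field spin glasses, arXiv:2003.06741.
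15. M. Sellke, Exponentially slow mixing of the low temperature SK model, preprint, 2025.
16. Á. Backhausz, B. Szegedy, On the almost eigenvectors of random regular graphs, arXiv:1607.04785.
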